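\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\slr}{{\mathfrak{sl}(2,\R)}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[Absolutely Continuous Spectrum Is a Dense Phenomenon]{Absolutely Continuous Spectrum Is a Dense Phenomenon for Schr\"odinger Operators over Minimal Dynamics}
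\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Schr\"odinger operators in $\ell^2(\Z)$ generated by a minimal homeomorphism and a continuous sampling function. The homeomorphism is assumed to have the small boundary property, which holds if it is uniquely ergodic, has finite entropy, or acts on a finite-dimensional space. We prove that, after an arbitrarily small uniform perturbation of the sampling function, the spectrum is the closure of an open set on which every operator in the family is purely absolutely continuous. Neither assumption on the dynamics can be omitted. As a consequence, counterexamples to the Kotani--Last conjecture are dense over every such base that is not equicontinuous.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

Absolutely continuous spectrum is the spectral type associated with conduction. In one dimension it is the rule for periodic media, and it is very hard to come by otherwise. This paper shows that it can nevertheless be created everywhere in the spectrum by an arbitrarily small change of a uniformly recurrent medium, without changing the dynamics that generates the medium.

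Let $T$ be a homeomorphism of a compact metric space $\Omega$. A sampling function $v\in C(\Omega,\R)$ determines the operators
\[
[H_\omega\psi](n)=\psi(n+1)+\psi(n-1)+v(T^n\omega)\psi(n),\qquad\omega\in\Omega,
\]
in $\ell^2(\Z)$ and the cocycles $A_{v,E}(\omega)=\mat{E-v(\omega)}{-1}{1}{0}$. For a cocycle $A$ we define $A^n$, $n\in\Z$, by $A^0=I$ and $A^{n+1}(\omega)=A(T^n\omega)A^n(\omega)$. If $T$ is minimal, then $\sigma(H_\omega)$ is a perfect set $\Sigma_v$ that does not depend on $\omega$. See \cite{DF22} for the general theory.

That theory puts severe restrictions on absolutely continuous spectrum. It forces the potential to be deterministic \cite{K84,R11}. It cannot occur for aperiodic ergodic potentials with finitely many values \cite{K89}. Over any aperiodic ergodic base, it is absent for generic $v$ \cite{AD05}.

Avila and Damanik \cite{AD25} recently began a study of properties that need not be generic, but hold for a dense set of sampling functions. They proved that a spectrum with finitely many gaps, a smooth integrated density of states, and a uniformly positive Lyapunov exponent are dense. They also announced joint work with Fillman on the density of localization. These are the features of a random insulator, and it is natural to ask whether conduction is dense as well.

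Over an odometer the answer is yes, because periodic sampling functions are dense. As far as we know, for no other infinite minimal system was it known that the sampling functions with non-empty absolutely continuous spectrum are dense. The classical aperiodic examples are limit-periodic \cite{AS81}, or analytic quasi-periodic at small coupling or high energy \cite{DS75,E92}. In the later examples that are not almost periodic \cite{A15,VY14}, the dynamics is constructed together with the operator.

The closest earlier result is due to Avila, Bochi, and Damanik \cite{ABD09,ABD12}. For a large class of minimal systems they showed that a small perturbation of $v$ makes the transfer matrices bounded at \emph{one} given energy in the spectrum. One energy carries no absolutely continuous spectrum. We pass from one energy to an interval, and then to a dense collection of intervals.

\subsection{The Main Spectral Results}

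The system $(\Omega,T)$ has the \emph{small boundary property} if every point has arbitrarily small open neighborhoods whose boundaries are null for all invariant probability measures. Uniquely ergodic systems have it, since all but countably many spheres around a point are null. For an infinite minimal system it is equivalent to zero mean dimension, so it also holds if $\Omega$ is finite-dimensional or $T$ has finite topological entropy \cite{L99,LW00}.

\begin{theorem}\label{t.main}
Let $T$ be a minimal homeomorphism of an infinite compact metric space $\Omega$ with the small boundary property. For a dense set of $v\in C(\Omega,\R)$, there is an open set $U\subset\R$ such that:
\begin{itemize}
\item[{\rm (a)}] $\Sigma_v$ is the closure of $U$;
\item[{\rm (b)}] $\|A^n_{v,E}(\omega)\|$ is bounded uniformly in $n\in\Z$ and $\omega\in\Omega$, and locally uniformly in $E\in U$;
\item[{\rm (c)}] for every $\omega\in\Omega$, the spectrum of $H_\omega$ is purely absolutely continuous on $U$. In particular, $\sigma_{\rm ac}(H_\omega)=\sigma(H_\omega)$, and the singular spectrum is nowhere dense.
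\end{itemize}
\end{theorem}

\begin{remark}
(i) There is no smallness assumption and no arithmetic condition. One may start from the almost Mathieu operator with any irrational frequency and any coupling, from the Fibonacci Hamiltonian, from a skew-shift potential, or from a potential generated by a minimal subshift of positive entropy. The Lyapunov exponent of the original family may be large at every energy.
\\[2mm]
(ii) The Lyapunov exponent vanishes on $U$, so our dense set is disjoint from the one in \cite{AD25}. It is meager by \cite{AD05}.
\\[2mm]
(iii) For these $v$ and every $\omega$, the spectral measure of $\delta_0$ has a non-zero absolutely continuous part. Hence the time-averaged moments of the position operator grow ballistically \cite{L96}.
\\[2mm]
(iv) We do not prove that the whole spectrum is purely absolutely continuous. The set $\Sigma_v\setminus U$ may carry singular spectrum, and our proof gives no lower bound for the measure of $U$.
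\end{remark}

Both assumptions on $T$ are needed.

\begin{theorem}\label{t.sharp}
{\rm (a)} Suppose that $T$ has an ergodic probability measure $\mu$ of full support and is not minimal. Then for a non-empty open set of $v$ we have $\sigma_{\rm ac}(H_\omega)\ne\sigma(H_\omega)$ for $\mu$-almost every $\omega$.

{\rm (b)} There is a minimal homeomorphism of a compact metric space such that, for a non-empty open set of $v$, we have $\sigma_{\rm ac}(H_\omega)\ne\sigma(H_\omega)$ for every $\omega$.
\end{theorem}

This settles the question for finite-dimensional $\Omega$, and for $T$ of finite topological entropy. Given a non-atomic ergodic measure of full support, the sampling functions whose almost sure spectrum equals their almost sure absolutely continuous spectrum are dense \emph{if and only if} $T$ is minimal.

\subsection{The Kotani--Last Conjecture Fails Densely}

The Kotani--Last conjecture asserted that an ergodic potential with some absolutely continuous spectrum is almost periodic. Avila \cite{A15} disproved it with a specially built weakly mixing system. It turns out that the conjecture fails near every potential, over every base in our class that leaves room for it to fail.

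\begin{theorem}\label{t.kl}
If the homeomorphism in Theorem~\ref{t.main} is not equicontinuous, then for a dense set of $v$ the statements {\rm (a)--(c)} hold and none of the potentials $n\mapsto v(T^n\omega)$ is almost periodic.
\end{theorem}

\section{Proofs}

Until Theorem~\ref{t.main} is proved, $(\Omega,T)$ satisfies its assumptions. Unlabelled norms of functions are supremum norms. When a function of $(E,\omega)$ is called smooth or holomorphic in $E$, all its $E$-derivatives are understood to be jointly continuous.

We create the intervals one at a time. Each step first makes the cocycle bounded at a single energy, and then cancels the backscattering on a small interval around it. Cancelling backscattering to finite order in a weak potential is a familiar idea in physics \cite{IK99,V25}. Here it is done exactly, by a Newton iteration. The main difficulty is to preserve the intervals that have already been created. We identify the obstruction to doing so, and show that if it is present throughout a portion of the spectrum, then that portion already contains an interval of the desired kind.

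We use the following standard facts several times. Let $N_n(J,\omega)$ be the number of eigenvalues in an open interval $J$ of the restriction of $H_\omega$ to $[0,n)$. If $J\cap\Sigma_v=\emptyset$, this number is bounded. If $J\cap\Sigma_v\neq\emptyset$, it tends to infinity uniformly in $\omega$, because by minimality a finitely supported approximate eigenvector recurs with bounded gaps. By oscillation theory, for every $x\in\R^2\setminus\{0\}$ the vector $A^n_{v,E}(\omega)x$ turns monotonically as $E$ crosses $J$, through the angle
\begin{equation}\label{e.sturm}
\pi N_n(J,\omega)+O(1).
\end{equation}

\subsection{A Single Energy}

\begin{definition}
A cocycle $A\in C(\Omega,\SL(2,\R))$ is \emph{non-resonant} if there is a continuous $B_0=\mat{b_1}{\bar b_1}{b_2}{\bar b_2}$ with $\det B_0=i$ such that
\[
B_0(T\omega)^{-1}A(\omega)B_0(\omega)=\diag(\alpha(\omega),\bar\alpha(\omega))
\]
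and, with $\lambda_0=\bar\alpha/\alpha$, the functions $\lambda_0\, f\circ T-f$, $f\in C(\Omega,\C)$, are dense in $C(\Omega,\C)$.
\end{definition}

This property is invariant under continuous conjugacy. The first two steps of the next proof adapt ideas from \cite{B02,AB07,ABD12,BN15}. This is the only place where the small boundary property is used.

\begin{lemma}\label{l.one}
If $E_0\in\Sigma_v$, then $A_{v,E_0}$ is a uniform limit of non-resonant cocycles.
\end{lemma}

\begin{proof}
\emph{Towers.} Let $N\ge1$ and $\eta>0$. Take an open set with null boundary (for all invariant measures) whose return times are at least $N$. By minimality they are at most some $N'$. Partition this set according to the return time, and further into pieces with null boundary and diameter as small as we wish. The interiors $U_i$ of the pieces are the bases of disjoint open towers with heights $h_i\in[N,N']$, whose union has full measure for every invariant measure.

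By compactness of the set of invariant measures, there are open sets with compact closures $F_i\subset U_i$ whose towers have total measure greater than $1-\eta$ for every invariant measure. Then every sufficiently long orbit segment spends a fraction less than $\eta$ outside the towers over the $F_i$. If numbers in $[-\delta,\delta]$ are prescribed along one orbit segment through each tower, bump functions give an element of $C(\Omega,[-\delta,\delta])$ that takes these values on the corresponding levels $T^jF_i$.

\emph{Step 1.} Fix $\delta>0$, and let $C_0$ bound $\|A_{v,E}\|$ for $|E-E_0|\le\delta$. By \eqref{e.sturm} there is $m$ such that, for every $\omega$ and any two lines, some $A^m_{v,E}(\omega)$ with $|E-E_0|\le\delta$ maps the first line to the second.

Write a product of length $h\ge m$ as $P_+MP_-$, where $M$ is a block of $m$ factors. Moving the block by one site changes $\|P_-\|/\|P_+\|$ by a factor of at most $C_0^2$. So we can place it where this ratio lies in $[C_0^{-2},C_0^2]$. Shift the potential on the block by a constant in $[-\delta,\delta]$ so that $M$ maps the image of the line most expanded by $P_-$ to the line most contracted by $P_+$. By the singular value decomposition, the product now has norm at most a constant $C_1$ that is independent of $h$ and $\omega$.

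Do this in each tower, with bases of small diameter. We get $\hat A=A_{v+w,E_0}$ with $\|w\|\le\delta$ and, for large $n$,
\[
\|\hat A^n\|\le(C_1+1)^{n/N}C_0^{\eta n+2N'}\le e^{\delta n},
\]
provided that $N$ was chosen large and $\eta$ small.

\emph{Step 2.} Let $P(\omega)$ be the matrix $\sum_{n\in\Z}e^{-3\delta|n|}\hat A^n(\omega)^\top\hat A^n(\omega)$, normalized to have determinant one. Then $P'=\hat A^\top(P\circ T)\hat A$ obeys $e^{-6\delta}P\le P'\le e^{6\delta}P$. Let $L$ be the positive definite solution of $LP'L=P$. It is continuous and has determinant one. Testing the equation on the eigenvectors of $L$ shows that its eigenvalues lie in $[e^{-3\delta},e^{3\delta}]$. The cocycle $\hat AL$ is thus close to $\hat A$, and $P^{1/2}$ conjugates it to rotations. It is diagonalized by $B_0=2^{-1/2}P^{-1/2}\mat{1}{1}{-i}{i}$.

\emph{Step 3.} Keeping $B_0$ fixed, we may replace $\lambda_0$ by $\lambda_0e^{i\theta}$ for small $\theta\in C(\Omega,\R)$. Put $\mathcal V_\theta f=\lambda_0e^{i\theta}f\circ T$. For $x\in C(\Omega,\C)$ and $\kappa>0$, consider the open set of those $\theta$ for which $\|\frac1n\sum_{j<n}\mathcal V_\theta^jx\|<\kappa$ for some $n$.

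This set is dense. Indeed, given $\theta$, $\delta'\in(0,1)$, $\omega$, and $h$, Parseval's identity gives $t\in[-\delta',\delta']$ with
\[
\Big|\sum_{j<h}e^{ijt}\,\mathcal V_\theta^jx(\omega)\Big|\le(\pi h/\delta')^{1/2}\|x\|.
\]
Add such a constant to $\theta$ on each tower, with $N$ large and with $\eta$ and the bases small.

By Baire's theorem there are arbitrarily small $\theta$ that lie in these sets for a dense sequence of $x$ and all $\kappa$. Since $x$ differs from each of its averages by an element of the range of $\mathcal V_\theta-1$, this range is dense.
\end{proof}

\subsection{The Linear Problem}

\begin{definition}
Let $X$ be a finite disjoint union of compact intervals. A \emph{system} on $X$ consists of a function $s:X\to(0,1]$ that is constant on components, and functions $\lambda,\tau,a$ on $X\times\Omega$ that are smooth in $\xi\in X$, with
\[
|\lambda|=1,\qquad\tau>0,\qquad\partial_\xi\lambda=is\tau\lambda.
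\]
For $n\in\Z$, define $\Lambda_n$ by $\Lambda_0=1$ and $\Lambda_{n+1}(\xi,\omega)=\Lambda_n(\xi,\omega)\lambda(\xi,T^n\omega)$, and put $\varphi_n(\xi,\omega)=\Lambda_n(\xi,\omega)a(\xi,T^n\omega)$.
\end{definition}

The number $s$ will be the scale of an energy interval, and we need estimates that are uniform as $s\to0$. Integration by parts shows that, for $x$ supported in the interior of one component,
\begin{equation}\label{e.ibp}
\Big|\int x\,\Lambda_n^{\pm1}\,d\xi\Big|\le C_j(1+s|n|)^{-j}\|x\|_{C^j}.
\end{equation}
Here $C_j$ depends only on $X$, a lower bound for $\tau$, and a bound for $\|\tau\|_{C^j}$.

Fix $\chi\in C_c^\infty(\operatorname{int}X)$ and an open set $O$ on which $\chi=1$. Put
\[
K(\xi,\xi',\omega)=\frac{\exp\big(is\int_{\xi'}^\xi\tau(t,\omega)\,dt\big)-1}{2\pi is(\xi-\xi')}
\]
if $\xi$ and $\xi'$ lie in the same component, and $K=0$ otherwise. This kernel is smooth. It depends continuously on $(s,\tau)\in[0,1]\times C^4$ with values in $C^4$. If $s=0$ and $\tau$ does not depend on $\xi$, it equals $\tau/2\pi$. For fixed $\omega$ and $p\in\Z$, let
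\[
(K_px)(\xi)=\int sK(\xi,\xi',T^p\omega)\,\chi(\xi')x(\xi')\overline{\Lambda_p(\xi',\omega)}\,d\xi'.
\]

\begin{lemma}\label{l.repr}
For $x\in C^\infty(X)$ we have $\chi x=\sum_{p\in\Z}\Lambda_pK_px$, with convergence in every $C^k(X)$. For $x\in C^2(X)$ the identity holds with uniform convergence.
\end{lemma}

\begin{proof}
We may assume that $X$ is an interval. Let $\Pi_\pm$ be the projections onto positive and negative frequencies in $L^2(\R)$. Off the diagonal, $\Pi_+$ has the kernel $i/(2\pi(\xi-\xi'))$. Therefore
\[
\Lambda_pK_px=\Lambda_p\Pi_+(\bar\Lambda_p\chi x)-\Lambda_{p+1}\Pi_+(\bar\Lambda_{p+1}\chi x),
\]
and the sum telescopes:
\[
\chi x-\sum_{p=-N}^{N-1}\Lambda_pK_px=\Lambda_{-N}\Pi_-(\bar\Lambda_{-N}\chi x)+\Lambda_N\Pi_+(\bar\Lambda_N\chi x).
\]
The phase of $\Lambda_N$ has first derivative at least $cN$, and all its derivatives are $O(N)$. Hence the Fourier transform of $\bar\Lambda_N\chi x$ at frequency $t\ge0$ is $O((t+N)^{-j})$ for every $j$. The other term is symmetric, so the right-hand side tends to zero in every $C^k(X)$. The last statement follows by approximation from \eqref{e.ibp}.
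\end{proof}

A \emph{pair} $(\gamma,\omega)$ consists of a complex distribution $\gamma$ with compact support in $O$ and a point $\omega\in\Omega$. Its \emph{translates} are $(\Lambda_n\gamma,T^n\omega)$, where $\Lambda_n=\Lambda_n(\cdot,\omega)$. Translation shifts the sequence
\[
y_n=y_n(\gamma,\omega)=\Re\langle\gamma,\varphi_n(\cdot,\omega)\rangle,\qquad n\in\Z.
\]
Write $\|\cdot\|_{-k}$ for the norm dual to $C^k(X)$. A pair is \emph{bounded} if $\sup_n\|\Lambda_n\gamma\|_{-2}<\infty$. A sequence of pairs \emph{converges} if the points converge and the distributions converge in some norm $\|\cdot\|_{-k}$. Each $y_n$ is continuous under this convergence. Sets that are bounded in $\|\cdot\|_{-k}$ are precompact in $\|\cdot\|_{-k-1}$.

\begin{lemma}\label{l.limit}
If $\gamma\ne0$, then some sequence of positive multiples of translates of $(\gamma,\omega)$ converges to a bounded pair $(\gamma',\omega')$ with $\gamma'\ne0$.
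\end{lemma}

\begin{proof}
By Lemma~\ref{l.repr} and \eqref{e.ibp}, every pair satisfies
\begin{equation}\label{e.reg}
\|\gamma\|_{-j}\le C_{j,k}\sum_p(1+|p|)^{-j}\|\Lambda_p\gamma\|_{-k}
\end{equation}
for all $j,k$, with constants that depend only on the system and $\chi$.

Let $\gamma$ have order $m$. Then $\Gamma_n=\|\Lambda_n\gamma\|_{-m-3}=O((1+|n|)^m)$. For $t\ge1$, let $n_t$ maximize $\Gamma_n(1+|n|/t)^{-m-1/2}$. Then
\[
\Gamma_{n_t+p}\le(1+|p|/t)^{m+1/2}\,\Gamma_{n_t}.
\]
By \eqref{e.reg}, the distributions $\Lambda_{n_t}\gamma/\Gamma_{n_t}$ are bounded in $\|\cdot\|_{-m-2}$. Along a sequence $t\to\infty$ we obtain a limit $(\gamma',\omega')$ with $\|\gamma'\|_{-m-3}=1$, all of whose translates have norm at most one in $\|\cdot\|_{-m-3}$. It is bounded by \eqref{e.reg} with $j=2$.
\end{proof}

A \emph{control} $c$ is a finite family of functions $c_n\in C(\Omega,\R)$, indexed by integers. Put
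\[
\Phi c(\xi,\omega)=\sum_nc_n(\omega)\varphi_n(\xi,\omega),\qquad c*t=\sum_n(c_nt)\circ T^{-n}\quad\text{for }t\in C(\Omega,\R).
\]
We call $h\in C(\Omega,C^2(X))$ \emph{null} on an open set $O'\subset\operatorname{int}X$ if
\[
\sum_{n\in\Z}\int\psi(\xi)\Lambda_n(\xi,\omega)h(\xi,T^n\omega)\,d\xi=0\qquad\text{for all }\psi\in C_c^\infty(O'),\ \omega\in\Omega.
\]
By \eqref{e.ibp}, the series converges absolutely and the null functions form a closed subspace. Reindexing the series shows that $t\,\Phi c-(c*t)a$ is null.

\begin{lemma}\label{l.linear}
Fix $X,\chi,O$, a positive function $\tau^\circ$ on $X\times\Omega$ that is smooth in $\xi$, and a locally constant $s^\circ:X\to[0,1]$. Assume that $\tau^\circ$ does not depend on $\xi$ on the components where $s^\circ=0$. Then there are $\kappa,C>0$ and $x_1,\dots,x_L\in C^\infty(X)$, constant on those components, with the following property. Suppose that a system and controls $c^1,\dots,c^L$ satisfy, uniformly in $\omega$,
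\begin{equation}\label{e.close}
\|s-s^\circ\|+\|\tau-\tau^\circ\|_{C^4}\le\kappa,\qquad\|x_l-\Phi c^l\|_{C^2}\le\kappa\quad(1\le l\le L).
\end{equation}

{\rm (a)} If $(\gamma,\omega)$ is bounded and $\Re\langle\Lambda_p\gamma,\Phi c^l(\cdot,T^p\omega)\rangle=0$ for all $p,l$, then $\gamma=0$.

{\rm (b)} For every $h\in C(\Omega,C^2(X))$ there are $t_l\in C(\Omega,\R)$ with $\|t_l\|\le C\sup_\omega\|h\|_{C^2}$ such that $h+(\sum_lc^l*t_l)a$ is null on $O$.
\end{lemma}

\begin{proof}
Let $X$ have $q$ components. Let $m_p$ be the sum over the components of $(6q)^{-1}s(1+s|p|)^{-2}$, so that $\sum_pm_p\le1/2$. Replace $K$ in the definition of $K_p$ by a kernel whose derivatives $\partial_\xi^i\partial_{\xi'}^j$, $i,j\le2$, are bounded by $\kappa'$. By \eqref{e.ibp}, the resulting operator has norm at most $C'\kappa'm_p$ on $C^2(X)$, with $C'$ independent of $s$.

Approximate the kernel belonging to $(s^\circ,\tau^\circ)$, in this sense and uniformly in $\omega$, by a finite sum $\sum_lx_l(\xi)z_l(\xi',\omega)$ with error less than $1/(4C')$. Bernstein polynomials in $\xi$ do this on each component, and a constant suffices where $s^\circ=0$. Add the functions $ix_l$ to the list, so that real coefficients can be used. If $\kappa$ is now chosen small, then \eqref{e.close} gives
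\begin{equation}\label{e.split}
K_px=\sum_lt_{l,p}\,\Phi c^l(\cdot,T^p\omega)+\rho_p,
\end{equation}
with $t_{l,p}\in\R$, $|t_{l,p}|\le C''m_p\|x\|_{C^2}$, and $\|\rho_p\|_{C^2}\le m_p\|x\|_{C^2}$. Both $t_{l,p}$ and $\rho_p$ are continuous in $(x,\omega)$.

(a) Let $\Gamma=\sup_p\|\Lambda_p\gamma\|_{-2}$. Lemma~\ref{l.repr} and \eqref{e.split} give $|\Re\langle\gamma,x\rangle|\le\frac12\Gamma\|x\|_{C^2}$ for smooth $x$. So $\|\gamma\|_{-2}\le\Gamma/2$. The same holds for all translates, and hence $\Gamma=0$.

(b) Evaluate $t_{l,p}$ and $\rho_p$ at $(h(\cdot,T^{-p}\omega),T^{-p}\omega)$ and sum over $p$. Call the sums $t_l'(\omega)$ and $h'(\cdot,\omega)$. Then $h-\sum_lt'_l\,\Phi c^l-h'$ is null on $O$. To see this, apply Lemma~\ref{l.repr} to $h(\cdot,T^n\omega)$ at the point $T^n\omega$, multiply by $\psi\Lambda_n(\cdot,\omega)$, integrate, and sum over $n$. The double series converges absolutely by \eqref{e.ibp}.

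The norm of $h'$ is at most half that of $h$. Iterating and summing gives functions $t_l$ with the stated bound for which $h+\sum_lt_l\,\Phi c^l$ is null. Finally, replace $t_l\,\Phi c^l$ by $(c^l*t_l)a$.
\end{proof}

\begin{lemma}\label{l.cohom}
Let $\Delta$ be an open disk centered on $\R$, and let $\lambda,h$ be holomorphic in $\xi\in\Delta$, with $h$ bounded. Suppose that $|\lambda|=1$ for real $\xi$, that $\partial_\xi\lambda=is\tau\lambda$ with $0<s\le1$ and $\Re\tau\ge c>0$, and that $h$ is null on $\Delta\cap\R$. Then
\[
\lambda\,f\circ T-f=h
\]
has a solution that is holomorphic in $\Delta$. At distance at least $d$ from $\partial\Delta$ it obeys $|f|\le C\|h\|/(sd)$, where $C$ depends only on $c$ and an upper bound for the radius.
\end{lemma}

\begin{proof}
We have $|\lambda|\le e^{-cs\Im\xi}$ for $\Im\xi\ge0$, and the reverse inequality for $\Im\xi\le0$. Define $f$ as $-\sum_{n\ge0}\Lambda_n\,h\circ T^n$ above the axis and as $\sum_{n<0}\Lambda_n\,h\circ T^n$ below it. It solves the equation, and $|f|\le C\|h\|/(s|\Im\xi|)$.

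Integrate the $n$th term against a test function along a horizontal line near the axis. Two integrations by parts bound the result by $O(n^{-2})$, uniformly in the line. So both series have distributional boundary values, which can be computed term by term. They agree because $h$ is null. By Painlev\'e's theorem for distributions, $f$ is holomorphic in $\Delta$.

On the circle $|\xi-x|=d$ with $x\in\R$ we have $|(\xi-x)^2-d^2|=2d|\Im\xi|$. The maximum principle for $((\xi-x)^2-d^2)f$ gives the stated bound on the vertical diameter of this circle. Points farther from the axis have already been treated. Continuity in $\omega$ is clear off the axis, and extends to $\Delta$ by Vitali's theorem.
\end{proof}

\subsection{Admissible Triples and Obstructions}

For a holomorphic function $x$, write $x^*(E)=\overline{x(\bar E)}$. A \emph{frame} is a matrix function $B(E,\omega)=\mat{b_1}{b_1^*}{b_2}{b_2^*}$ with $\det B=i$ that is holomorphic in $E$ on a domain symmetric about $\R$. Given $v$, we have
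\[
M:=(B\circ T)^{-1}A_{v,E}B=\begin{pmatrix}\alpha&\beta\\ \beta^*&\alpha^*\end{pmatrix}.
\]
For all frames below, $\alpha$ has no zeros. We put
\[
g=\beta/\alpha,\qquad\lambda=\alpha^*/\alpha,\qquad\tau=-i\,\partial_E\lambda/\lambda,\qquad a=i(b_1^*)^2.
\]
With $Z=\mat0010$ we have $A_{v+w,E}=A_{v,E}(I+wZ)$ and
\begin{equation}\label{e.Z}
B^{-1}ZB=\begin{pmatrix}ib_1b_1^*&a\\a^*&-ib_1b_1^*\end{pmatrix}.
\end{equation}

Suppose that $g=0$. Then $M$ is unitary for real $E$, and so
\begin{equation}\label{e.bounded}
\|A^n_{v,E}(\omega)\|\le\sup_{\omega'}\|B(E,\omega')\|^2\qquad(E\in\R).
\end{equation}
Moreover, differentiating $M_{12}=0$ with respect to $E$ gives
\begin{equation}\label{e.cob}
a=\lambda\,h_0\circ T-h_0,\qquad\text{where }h_0=-(B^{-1}\partial_EB)_{12}.
\end{equation}

\begin{definition}
A triple $(v,D,B)$ is \emph{admissible} if:
\begin{itemize}
\item $v$ is non-constant, and $D$ is a finite, possibly empty, union of open disks with real centers and disjoint closures;
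\item $B$ is a frame on a neighborhood of $\bar D$, with $g=0$ and $\Re\tau>0$;
\item no pair $(\gamma,\omega)$ with $\gamma\ne0$ supported in $S:=\bar D\cap\R$ has $y_n=0$ for all $n$.
\end{itemize}
Here $\lambda,\tau,a$ are regarded as a system with $s=1$ on a small neighborhood of $S$. Let $D^\delta$ be obtained by decreasing all radii by $\delta$, which is always taken smaller than these radii. A \emph{$\delta$-perturbation} of the triple is a triple $(v',D^{\delta'},B')$ with $0\le\delta'\le\delta$, $\|v'-v\|<\delta$, and $\|B'-B\|<\delta$ on $D^{\delta'}\times\Omega$.
\end{definition}

\begin{remark}\label{r.stable}
Given an admissible triple and $\delta>0$, there is $\delta_*>0$ with the following property. If $v'$ has a frame $B'$ on $D^{\delta/4}$ with $g=0$, and $\|v'-v\|+\|B'-B\|<\delta_*$, then $(v',D^\delta,B')$ is admissible.

Indeed, take $X=\overline{D^{\delta/2}}\cap\R$ and $O\supset\overline{D^\delta}\cap\R$. By the Hahn--Banach theorem, the real span of the $\varphi_n(\cdot,\omega)$ is dense in $C^2(X)$ for each $\omega$. A partition of unity on $\Omega$ gives controls that satisfy \eqref{e.close} with $\kappa/2$ for the original system. They then satisfy \eqref{e.close} for the new one. Now apply Lemmas~\ref{l.limit} and \ref{l.linear}(a).
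\end{remark}

Fix an admissible triple and a real energy $E_0$, and write $A=A_{v,E_0}$. For a real symmetric matrix $Q$ and $\omega\in\Omega$, put $Q_n=A^n(\omega)QA^n(\omega)^\top$.

\begin{definition}
A pair $(\gamma,\omega)$ with $\gamma\neq0$ supported in $S$ is an \emph{obstruction} at $E_0$ if, for some $Q$, we have $y_n(\gamma,\omega)=(Q_n)_{11}$ for all $n$. If there is no obstruction, $E_0$ is \emph{unobstructed}.
\end{definition}

If $y_n=(Q_n)_{11}$, then $(Q_n)_{22}=y_{n-1}$ and, with $V_n=E_0-v(T^n\omega)$,
\[
y_{n+1}=V_n^2y_n-2V_n(Q_n)_{12}+y_{n-1}.
\]
Since $v$ is non-constant and $T$ is minimal, $|V_n|$ exceeds a fixed positive number with bounded gaps. Hence there are $C$ and $N_0$, independent of $\omega$, with
\begin{equation}\label{e.Q}
\|Q\|\le C\max_{|n|\le N_0}|y_n|.
\end{equation}
In particular, non-zero limits of obstructions at $E_0$ are obstructions. By Lemma~\ref{l.limit}, if there is an obstruction, then there is a bounded one.

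Put $Z_n(\omega)=A^n(\omega)^{-1}ZA^n(\omega)$, and for a control $c$ put $\Psi c=\sum_nc_nZ_n$. Let $R=\mat0{-1}10$, and let $\zeta_n^\top$ be the first row of $A^n(\omega)$. Then $Z_n=R\zeta_n\zeta_n^\top$ and $(Q_n)_{11}=\zeta_n^\top Q\zeta_n$. Thus the sequences $(Q_n)_{11}$ are exactly the values on $Z_n$ of the linear functionals on $\slr$. The Hahn--Banach theorem, \eqref{e.Q}, and a partition of unity now show that, if $E_0$ is unobstructed,
\begin{equation}\label{e.joint}
\text{the functions $(\Phi c,\Psi c)$ are dense in }C\big(\Omega,\,C^2(S)\oplus\slr\big).
\end{equation}
An unobstructed energy lies outside $S$. Indeed, for $E_0\in S$ we have $\varphi_n(E_0,\omega)=(B^{-1}Z_nB)_{12}$, so the point mass at $E_0$ is an obstruction.

\begin{lemma}\label{l.obstructed}
Let $(v,D,B)$ be admissible, and let $J$ be an open interval that meets $\Sigma_v$. If there is an obstruction at every energy in $J\cap\Sigma_v$, then $\|A^n_{v,E}(\omega)\|$ is uniformly bounded on some open subinterval of $J$.
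\end{lemma}

\begin{proof}
\emph{Step 1: a bounded obstruction has $\det Q\neq0$.} Otherwise $Q$ is semidefinite, and we may assume that $y_n\ge0$. By \eqref{e.cob}, $y_n=z_{n+1}-z_n$ for the bounded sequence $z_n=\Re\langle\Lambda_n\gamma,h_0(\cdot,T^n\omega)\rangle$. So $y$ is summable. Every limit of translates as $n\to\pm\infty$ therefore has $y\equiv0$, and it vanishes by admissibility. Thus $z_n\to0$ as $n\to\pm\infty$. It follows that $\sum y_n=0$, so $y\equiv0$, contrary to admissibility.

\emph{Step 2: at an obstructed energy, the cocycle is bounded or has a continuous invariant unordered pair of distinct lines.} Suppose that it is unbounded. By minimality it is unbounded along every orbit.

For a bounded obstruction, $Q_n$ is bounded by \eqref{e.Q}. So $Q$ cannot be definite, and Step~1 gives $\det Q<0$. Two bounded obstructions at the same $\omega$ must be proportional. Otherwise, by admissibility, their matrices would span a plane, on which the Lorentz form $\det$ is negative definite. Their Lorentz cross product would then be a definite matrix with a bounded orbit.

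Take a bounded obstruction with $\det Q=-1$. The closure of $\{(T^n\omega,Q_n)\}$ is compact and projects onto $\Omega$, and each of its points comes from a bounded obstruction. Its fibers are therefore single points up to sign, and we obtain a continuous invariant field $\pm Q(\omega)$. Writing $Q=xx'^\top+x'x^\top$ gives the lines $\R x$ and $\R x'$.

\emph{Step 3: only countably many energies in $\Sigma_v$ have such a pair of lines.} Otherwise, by separability, there are such energies $E_1<E_2<E_3$ which, together with their line fields, are as close as we wish to one fixed energy and its line field. Start solutions at $E_1$ and $E_3$ in corresponding lines. The two lines of a pair are uniformly separated, so by induction on $n$ the lifted angles of the two solutions stay close for all $n$. By \eqref{e.sturm}, $N_n((E_1,E_3),\omega)$ is bounded. This contradicts $E_2\in\Sigma_v$.

\emph{Step 4.} The cocycle is thus bounded at all but countably many points of $J\cap\Sigma_v$. As $\Sigma_v$ is perfect, Baire's theorem gives an open interval $J'\subset J$ that meets $\Sigma_v$, with a uniform bound on $J'\cap\Sigma_v$. It remains to show that $J'\subset\Sigma_v$. For this it suffices to show that an energy $E_0$ with bounded cocycle is not an endpoint of a component of $\R\setminus\Sigma_v$.

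For $E\neq E_0$ near $E_0$, the vectors $x_n=A^n_{v,E_0}(\omega)^{-1}A^n_{v,E}(\omega)x_0$ obey $x_{n+1}=(I-(E-E_0)Z_n)x_n$. Hence
\[
\det(x_n,x_{n+1})=-(E-E_0)\langle\zeta_n,x_n\rangle^2.
\]
The $\zeta_n$ are bounded and $\det(\zeta_{n+1},\zeta_n)=1$. So $x_n$ turns monotonically, and by at least $c|E-E_0|$ in any two consecutive steps. The lifted angles of the solutions at $E$ and $E_0$ therefore drift apart. By \eqref{e.sturm}, there is spectrum strictly between $E_0$ and $E$.
\end{proof}

\subsection{The Newton Iteration}

Part (a) of the next proposition is a version of the projection lemma of \cite{ABD09,ABD12} that preserves the existing intervals. Part (b) creates a new interval.

\begin{proposition}\label{p.newton}
Let $(v,D,B)$ be admissible, let $E_0$ be unobstructed, and let $0<\delta<1$.

{\rm (a)} If $\tilde A\in C(\Omega,\SL(2,\R))$ is close enough to $A_{v,E_0}$, there is an admissible $\delta$-perturbation $(v',D^\delta,B')$ for which $E_0$ is unobstructed and $A_{v',E_0}$ is continuously conjugate to $\tilde A$.

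{\rm (b)} If $A_{v,E_0}$ is non-resonant, there is an admissible triple $(v',D^\delta\cup\Delta,B')$, where $\Delta$ is a disk centered at $E_0$, whose restriction to $D^\delta$ is a $\delta$-perturbation.
\end{proposition}

\begin{proof}
Let $G(f)=\mat1f{f^*}1$ and $B[f]=(1-ff^*)^{-1/2}BG(f)$. This is a frame when $f$ is small. If $(v,B)$ is replaced by $(v+w,B[f])$, then $M$ is replaced by a scalar multiple of $\diag(\alpha,\alpha^*)W$, where
\[
W=G(-\lambda\,f\circ T)\,G(g)\,(I+wB^{-1}ZB)\,G(f).
\]
Thus
\begin{equation}\label{e.update}
g_{\rm new}=W_{12}/W_{11},\qquad\lambda_{\rm new}=\lambda W_{22}/W_{11}.
\end{equation}
Suppose that $f$ and $\eta=\|g\|+\|w\|$ are small and that
\begin{equation}\label{e.homological}
\lambda\,f\circ T-f=g+wa.
\end{equation}
Then $G(-\lambda f\circ T)G(f)=(1-ff^*)I+O(\eta)$, and by \eqref{e.Z} the linear terms in $W_{12}$ cancel. Hence
\begin{equation}\label{e.quad}
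g_{\rm new}=O\big(\eta(\eta+\|f\|)\big),\qquad\lambda_{\rm new}/\lambda=1+O(\eta).
\end{equation}
It is important that no term of size $\|f\|^2$ appears, because in part (b) $f$ will be much larger than $\eta$.

\emph{Set-up for {\rm (a)}.} Let $\D=D$, $\xi=E$, and $s=r=1$. Put $X=\bar\D\cap\R$ and $O=\D^{\delta/4}\cap\R$, and apply Lemma~\ref{l.linear} with the given $s$ and $\tau$ as reference. (If $D$ is empty, everything concerning $X$ is simply omitted.)

By \eqref{e.joint} there are controls $d^1,d^2,d^3$ such that the $\Psi d^i(\omega)$ form a basis of $\slr$ for each $\omega$. This persists when $\Psi$ is computed for a nearby sampling function. So we can make any control \emph{neutral} for such a sampling function, meaning that $\Psi c=0$, by subtracting a combination of the $d^i$ with continuous coefficients. Choose $c^l$ with $(\Phi c^l,\Psi c^l)$ very close to $(x_l,0)$. Then the neutralized controls satisfy \eqref{e.close} for all sampling functions and systems near the given ones.

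Write $\tilde A=A_{v,E_0}e^{F_0}$ and $\varepsilon_0=\|F_0\|$.

\emph{Set-up for {\rm (b)}.} Let $\D$ be the disjoint union of $D$ and the disk $|\xi|<2$. On $D$ we take $\xi=E$ and $s=1$. On the new disk we take $E=E_0+r\xi$ and $s=r$, with $r>0$ small. Define $X$ and $O$ from $\D$ as before.

Let $B_0$ and $\lambda_0$ be given by non-resonance, and put $a_0=i\bar b_1^2$ and $\tau_0=2|b_1|^2>0$. Apply Lemma~\ref{l.linear} with the given $s,\tau$ as reference on $S$, and with $s^\circ=0$, $\tau^\circ=\tau_0$ on the new component. For the data $\lambda_0,a_0$ we have $\Phi c=(B_0^{-1}\,\Psi c\,B_0)_{12}$, and the map $Y\mapsto(B_0^{-1}YB_0)_{12}$ sends $\slr$ onto $\C$. Since the $x_l$ are constant on the new component, \eqref{e.joint} gives controls $c^l$ that satisfy \eqref{e.close} for all systems near these reference data.

Given any $\varepsilon_0>0$, choose $f_0\in C(\Omega,\C)$ with $\|\lambda_0f_0\circ T-f_0+a_0\|\le\varepsilon_0/3$. On the new disk, use the frame $B_0[r\xi f_0]$. By \eqref{e.update} with $w=-r\xi$,
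\[
g=-r\xi(\lambda_0f_0\circ T-f_0+a_0)+O(r^2),\qquad\lambda=\lambda_0\big(1+ir\xi\tau_0+O(r^2)\big)
\]
for $|\xi|\le3$. So for $r$ small, depending on $f_0$, we have $\|g\|\le r\varepsilon_0$ on $\D$, and the frame and its system are as close as we wish to the reference data. The constants below are then independent of $f_0$, $r$, and $\varepsilon_0$.

\emph{The iteration.} Let $\D_j=\D^{\delta_j}$ with $\delta_j=(\frac34-2^{-j-1})\delta$. At stage $j$ we have:
\begin{itemize}
\item a sampling function $v_j$ and a frame on $\D_j$ with $\|g\|\le r\varepsilon_j$ and $\Re\tau\ge c>0$;
\item a system $(\hat\lambda,\hat\tau,\hat a)$ on all of $X$, close to the reference data, that agrees with the system of the frame on $\D_j\cap\R$;
\item in case (a), a cocycle $\tilde A_j=A_{v_j,E_0}e^{F_j}$ conjugate to $\tilde A$, with $\|F_j\|\le\varepsilon_j$.
\end{itemize}
Write $\lesssim$ for inequality up to a factor $C^{j+1}$. Choose equally spaced domains $\D_j\supset\D_{(1)}\supset\dots\supset\D_{(4)}\supset\D_{j+1}$. Let $\psi$ be a smooth cutoff on $X$ that is supported in $\D_{(1)}$ and equals one in $\D_{(2)}$. Let $\psi'$ be one that is supported in $\D_{(4)}$ and equals one in $\D_{j+1}$. Their $C^k$ norms can be taken to be at most $C_k^{j+1}$.

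In case (b), put $w'=0$. In case (a), compute $\Psi$ for $v_j$, neutralize the $c^l$, write $F_j=\sum_it_i'\,\Psi d^i$, and put $w'=\sum_id^i*t'_i$. Apply Lemma~\ref{l.linear}(b), for the system on $X$, to $h=\psi g+w'\hat a$, and put $w=w'+\sum_lc^l*t_l$. By Cauchy's estimates, $\|w\|\lesssim r\varepsilon_j$. Moreover, $g+wa$ is null on $\D_{(2)}\cap\R$. Lemma~\ref{l.cohom} solves \eqref{e.homological}, and since $s\ge r$ we have $\|f\|\lesssim\varepsilon_j$ on $\D_{(3)}$.

Set $v_{j+1}=v_j+w$ and replace the current frame $B$ by $B[f]$. By \eqref{e.quad}, on $\D_{(3)}$,
\[
\|g_{\rm new}\|\lesssim r\varepsilon_j^2,\qquad\|\log(\lambda_{\rm new}/\lambda)\|\lesssim r\varepsilon_j.
\]
Update the system on $X$ by
\[
\hat\lambda_{\rm new}=\hat\lambda\exp\big(\psi'\log(\lambda_{\rm new}/\lambda)\big),\qquad\hat a_{\rm new}=\hat a+\psi'(a_{\rm new}-a).
\]
Then $\hat\lambda$, $\hat\tau$, and $\hat a$ change by at most $C_k^{j+1}\varepsilon_j$ in $C^k(X)$, and $\tau$ changes by $\lesssim\varepsilon_j$ on $\D_{j+1}$.

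In case (a), put $\mathcal UY=A_{v_j,E_0}^{-1}(Y\circ T)A_{v_j,E_0}$. For every control,
\[
(c*t)Z-t\,\Psi c=\sum_n(1-\mathcal U^n)\big[((c_nt)\circ T^{-n})Z\big].
\]
As the $c^l$ are neutral, $wZ=F_j+\mathcal UY-Y$ for some $Y\in C(\Omega,\slr)$ with $\|Y\|\lesssim\varepsilon_j$. Put $\tilde A_{j+1}=e^{Y\circ T}\tilde A_je^{-Y}$. Then $e^{F_{j+1}}=(I-wZ)e^{\mathcal UY}e^{F_j}e^{-Y}$, so $\|F_{j+1}\|\lesssim\varepsilon_j^2$.

We can therefore take $\varepsilon_{j+1}=C^{j+1}\varepsilon_j^2$. For small $\varepsilon_0$, the series $\sum_jC_k^{j+1}\varepsilon_j$ converges for every $k$, and its sum tends to zero with $\varepsilon_0$. So the inductive assumptions persist.

\emph{Conclusion.} The sampling functions converge to some $v'$. The frames converge on $\D^{3\delta/4}$ to a frame $B'$ with $g=0$ and $\Re\tau>0$. The systems on $X$ converge in $C^\infty$ to a system that satisfies \eqref{e.close}. In case (a) the conjugacies converge as well.

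A bounded pair supported in $\overline{\D^\delta}\cap\R$ with $y\equiv0$ vanishes by Lemma~\ref{l.linear}(a). By Lemma~\ref{l.limit}, the new triple is admissible on $\D^\delta$. In case (b), the new disk is separated from the old ones in the $E$-plane for small $r$, because $E_0\notin S$. In case (a), a bounded obstruction at $E_0$ would satisfy the hypothesis of Lemma~\ref{l.linear}(a), because the limiting controls are neutral for $v'$. So $E_0$ remains unobstructed.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Non-constant sampling functions are dense, and each of them forms an admissible triple with $D=\emptyset$. Start from such a triple. Let $J_1,J_2,\dots$ be the open intervals with rational endpoints. At step $k$ there are two possibilities.

\emph{Case 1: for arbitrarily small $\delta$, the current triple has an admissible $\delta$-perturbation whose spectrum contains an unobstructed energy $E_0\in J_k$.} Pass to such a perturbation. By Lemma~\ref{l.one} and Proposition~\ref{p.newton}(a), a further small perturbation makes the cocycle at $E_0$ non-resonant and leaves $E_0$ unobstructed. Proposition~\ref{p.newton}(b) then adds a disk centered at $E_0$.

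\emph{Case 2: there is $\delta_k>0$ such that no admissible $\delta_k$-perturbation has such an energy.} Leave the triple unchanged.

All changes in Case~1 are as small as we wish. We choose them so that:
\begin{itemize}
\item the sampling functions converge to some $v$, as close as we wish to the initial one;
\item each disk keeps at least half of its radius, and the frames converge uniformly on the limiting disks;
\item for each $k$ in Case~2, $v$ and the limiting frame give an admissible $\delta_k$-perturbation of the triple of step $k$.
\end{itemize}
The last requirement can be met by Remark~\ref{r.stable}. Only finitely many conditions are imposed at each step.

Let $U$ be the set of energies that have a neighborhood on which $\|A^n_{v,E}(\omega)\|$ is uniformly bounded. It is open, contained in $\Sigma_v$, and satisfies (b). Suppose that $J_k$ meets $\Sigma_v$. In Case~1, $J_k$ meets $U$ by \eqref{e.bounded}. In Case~2, every energy in $J_k\cap\Sigma_v$ is obstructed for the triple in the last requirement, so $J_k$ meets $U$ by Lemma~\ref{l.obstructed}. This proves (a). Finally, on an interval where all solutions are bounded, the spectrum is purely absolutely continuous \cite{S96,DF22}. This proves (c).
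\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
(a) Let $\Omega'$ be a non-empty proper closed invariant set. Take $v_0$ that vanishes on $\Omega'$ and has the value $10$ somewhere, and let $\|v-v_0\|<1$. Almost every $\omega$ has dense forward and backward orbits. For such $\omega$, the spectrum meets $[9,\infty)$. By \cite{LS99}, the absolutely continuous spectrum of each half-line restriction of $H_\omega$ lies in the spectrum of every limit of translates in that direction. A limit in $\Omega'$ gives $\sigma_{\rm ac}(H_\omega)\subset[-3,3]$.

(b) We use the construction of Lindenstrauss and Weiss \cite{LW00}. Let $W_0=[-1,1]$. Suppose that $W_k\subset[-1,1]^{q_k}$ is a set of words in which some sites are \emph{free} and the others have fixed values. Choose a finite concatenation $z_k$ of words from $W_k$ that contains, up to an error $1/(k+1)$, every concatenation of two such words. Put $W_{k+1}=W_k^{M_k}\times\{z_k\}$, with $M_k\ge3$ so large that the proportion of fixed sites stays below $1/100$.

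Let $\Omega$ consist of the sequences that are concatenations of words from $W_k$ for every $k$. The shift on $\Omega$ is minimal. Placing a word in the second slot at each higher level gives a continuous map $W_k\to\Omega$ that extends each word from $[0,q_k)$ to $\Z$.

Suppose that $|v(\omega)-100\,\omega_0|<1$ on $\Omega$. The spectrum meets $[-3,3]$, since $\omega_0$ can vanish. We show that there is no absolutely continuous spectrum in $(-50,50)$. Fix $E_0$ in this interval, and let $n=q_k$.

Divide $[0,n)$ from left to right as follows. Take a maximal, possibly empty, run $G_i$ of free sites. Then take the shortest following interval $I_i$ with more free than fixed sites, say $j_i+1$ and $j_i\ge1$. Then skip one separating site, and repeat. The last piece may be incomplete. At most $4n/100$ sites lie outside the runs $G_i$.

Give the free sites the value $1$ on $G_i$, the value $t_i\in[-1,1]$ on each complete $I_i$, and the value $0$ elsewhere. Consider the $(j_i+1)$-st lowest eigenvalue of $H_\omega$ restricted to $G_i\cup I_i$. It is at least $97$ when $t_i=1$ and at most $-97$ when $t_i=-1$, whatever the other parameters are. By the Poincar\'e--Miranda theorem, there is $\omega$ for which all these eigenvalues equal $E_0$. The solution at $E_0$ with $u(-1)=0$, $u(0)=1$ then vanishes at every separating site. So $|u(m-1)|\le|u(m)|/2$ for every $m\in\bigcup G_i$.

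Let $|E-E_0|\le\eta_n:=200^{-2n/25}/(10n)$. On $\bigcup G_i$, one step expands vectors in the cone $|u(m-1)|\le|u(m)|$ by at least $25$, and contracts angles between them. Elsewhere, one step has norm at most $200$, and so it expands angles by at most $200^2$. By induction, the directions of the solutions at $E$ and $E_0$ differ by at most $n\eta_n200^{2n/25}=1/10$. Hence
\[
\|A^n_{v,E}(\omega)\|\ge L_n:=25^{24n/25}\,200^{-n/25},\qquad\text{and}\qquad\eta_nL_n\to\infty.
\]

We finish with an argument from \cite{LS99}. Fix any $\omega'\in\Omega$, and consider the spectral measures of the first site for the restrictions of $H_{\omega'}$ to $[0,\infty)$ and $[1,\infty)$. Their absolutely continuous parts are equivalent. Let $\nu$ be the minimum of these two parts. The columns of $A^m_{v,E}(\omega')$ consist, up to sign, of the corresponding orthonormal polynomials. So $\int\|A^m_{v,E}(\omega')\|^2\,d\nu\le4$ for $m\ge0$. The Cauchy--Schwarz inequality and minimality give $\int\|A^n_{v,E}(\omega)\|\,d\nu\le4$ for all $n\geq0$ and $\omega$. Therefore
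\[
\nu([E_0-\eta_n,E_0+\eta_n])\le4/L_n=o(\eta_n).
\]
Since $E_0$ was arbitrary, the density of $\nu$ vanishes almost everywhere in $(-50,50)$. The left half-line is treated in the same way, so $H_{\omega'}$ has no absolutely continuous spectrum there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.kl}]
By minimality, if one potential generated by $v$ is almost periodic, then $\{v\circ T^n:n\in\Z\}$ is precompact in $C(\Omega,\R)$. The functions with this property form a closed subspace, which is proper when $T$ is not equicontinuous. Its complement is open and dense, so it meets the set in Theorem~\ref{t.main} in a dense set.
\end{proof}

\end{document}
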